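\documentclass{article}
\usepackage{amsmath,amssymb}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Cr}{\operatorname{cr}}
\newcommand{\head}[1]{\bigskip\noindent{\bf #1}}
\newcommand{\stm}[2]{\medskip{\bf #1.} {\em #2}\medskip}
\newcommand{\pf}{{\em Proof.} }
\newcommand{\done}{\hfill$\Box$\medskip}
\begin{document}

\begin{Large}
\centerline{On the number of long rows in an orchard}
\end{Large}

\vspace*{2ex}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

{\bf Abstract.} We prove Erd\H{o}s's conjecture that $n$ points in the real plane, with a bounded number on each line, span only $o(n^2)$ lines of four or more points. We also improve the best known lower bound for the number of such lines.

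\begin{quote}
Is it possible that a planar point set contains many collinear four-tuples, but it contains no five points on a line?

--- Erd\H{o}s's question, as put by J.~Solymosi and M.~Stojakovi\'c \cite{SS}
\end{quote}

\head{Introduction.}
Cubic curves supply sets of $n$ points with about $n^2/6$ lines of three and no line of four \cite{BGS}, and for large $n$ these sets are optimal \cite{GT}. For lines of $k\ge4$ points two questions arise. Question~1 asks how many $k$-point lines we can construct from $n$ points if no line may hold more than $k$. Question~2, due to Erd\H{o}s, asks whether the number must be $o(n^2)$. Elkies \cite{Elkies} gave a lower bound for Question~1, which Solymosi and Stojakovi\'c \cite{SS} greatly improved. We improve it again by a short argument (Theorem~1). Our main result, Theorem~2 near the end of the paper, answers Question~2 in the affirmative for every $k\ge4$.

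We begin with notation and earlier bounds, and then give the construction. The rest of the paper concerns a supposed counterexample to the conjecture. We first study its degenerations, and find that at most one of four classes of its points can be pushed onto a line. Next we cut it into bounded pieces, called patches. A comparison of two height estimates over a function field shows that most patches are rigid. A covering argument then fits a positive proportion of them to a single lattice over a number field. This gives the configuration an additive structure, which forces many collinear points. We end with an account of the ideas borrowed from earlier work.

\head{Definitions of $t_k^{(r)}$ and $T_k^{(r)}$; earlier bounds.}
Among sets of $n$ points in the real plane with no $r$ collinear, let $t_k^{(r)}(n)$ be the largest number of lines with exactly $k$ points, and $T_k^{(r)}(n)$ the largest number with at least $k$. Counting pairs shows that both are $O(n^2)$.

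For $k\ge4$, Gr\"unbaum \cite{Gr} proved $t_k^{(k+1)}(n)=\Omega(n^{1+1/(k-2)})$. Ismailescu \cite{Is}, Brass \cite{Brass} and Elkies \cite{Elkies} raised the exponent for $k\ge5$; Elkies's exponent is $\log_kM$ with $2k\le M\le2k+3$. The best bound we know of is that of \cite{SS}: for large $n$,
\[
t_k^{(k+1)}(n)\ge n^{2-c/\sqrt{\log_2n}},\qquad c=2\log_2(4k+9),
\]
with $c=2\log_2(3k+6)$ for even $k$. Erd\H{o}s's conjecture that $t_k^{(k+1)}(n)=o(n^2)$ is Conjecture~12 of \cite[p.317]{BMP}. Elkies suggested the stronger statement $T_k^{(r)}(n)=o(n^2)$. Elekes and Szab\'o \cite{ES} proved it for points on an irreducible curve of bounded degree.

\head{Spheres in parallel hyperplanes.}
Like \cite{SS}, we adapt Behrend's construction \cite{Behrend}. The cube $\{1,\dots,m\}^D$ contains at least $(m^2/(k-1))^D$ arithmetic progressions $x_1,\dots,x_k$, constant ones included, since the ends need only be congruent modulo $k-1$. The first three of the numbers $|x_i|^2$ determine the others. So at least $m^{2D-6}(k-1)^{-D}D^{-3}$ progressions have all $k$ of these numbers in common.

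Place the points of the cube that lie on the $i$th of the resulting spheres in the hyperplane $\{i\}\times\R^D$. A line inside one of these hyperplanes holds at most two of our points, and any other line holds at most $k$. Each progression gives a line of exactly $k$. A generic projection to the plane preserves these properties.

Take $D=\lceil\sqrt{2\log n/\log(k-1)}\rceil$, fix $\eps>0$, and let $m$ be largest with $km^{D-2+\eps}\le n$. An integer $N$ has $N^{o(1)}$ representations as a sum of two squares, so each sphere holds at most $m^{D-2+\eps}$ points when $n$ is large. Add points in general position to reach $n$. The number of $k$-point lines is at least $n^2m^{-2-2\eps}(k-1)^{-D}/(4k^2D^3)$. Letting $\eps\to0$ we obtain:

\stm{Theorem 1}{For each $k\ge4$ we have $t_k^{(k+1)}(n)\ge n^{2-(c_k+o(1))/\sqrt{\log_2n}}$, where $c_k=\sqrt{8\log_2(k-1)}$.}

\centerline{$\begin{array}{c|cccccc}
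k&4&5&6&7&10&30\\ \hline
c\text{ of \cite{SS}}&8.34&9.72&9.17&10.42&10.34&13.17\\
c_k&3.56&4.00&4.31&4.55&5.04&6.23
\end{array}$}
\smallskip
\centerline{Table 1}

\head{Designs and their realizations.}
Fix $r$. A {\em design\/} consists of $n$ points of the real plane, no $r$ collinear, divided into four {\em classes\/} $P_1,\dots,P_4$, together with a set $Z$ of {\em blocks}. A block is a collinear quadruple with one point from each class, and different blocks lie on different lines. A sequence of designs is {\em dense\/} if $n\to\infty$ and $|Z|=\Omega(n^2)$. If $T_4^{(r)}(n)$ is not $o(n^2)$, random division into classes gives a dense sequence. We suppose that one exists and seek a contradiction.

We pass to subsequences without comment. A {\em refinement\/} of a dense sequence is a dense sequence obtained by deleting points and blocks. Its terms may be much smaller than the original ones.

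A {\em realization\/} of a design over a field is an injective map of its points to a projective space, under which the blocks are collinear and lie on different lines. We usually draw a plane realization dually, with a generic line at infinity. The points then become lines in an affine plane with coordinates $X,Y$, and the blocks become distinct {\em vertices}, each on four lines of different slopes. Linear changes of coordinates act on the slopes by M\"obius maps. A {\em crossing\/} is a pair of lines of different classes, located at their common point.

\stm{Lemma 1}{If $|Z|\ge cn^2$ and $R_0(c)\le R\le n$, then some subdesign has at most $R$ points and $\Omega(cR^2)$ blocks, with an absolute implied constant.}

\pf Dualize the given real points. By the cutting lemma \cite{CF}, the plane can be divided into $O(n^2/R^2)$ generalized triangles, each with its interior met by at most $R$ lines. An edge carries $O(R)$ vertices, so only $O(n^2/R)$ vertices are on boundaries. Take the triangle with the most interior vertices. \done

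Call a design {\em additive\/} if there are $\lambda\ne0$ and injections $u_i:P_i\to\C$ with $u_3=u_1+u_2$ and $u_4=u_1+\lambda u_2$ on every block. This holds if it has a complex realization in which each class is a family of parallel lines.

\stm{Lemma 2}{No dense sequence consists of additive designs.}

\pf Let $G\subset A\times B$ be the set of pairs $(u_1,u_2)$ from the blocks. Apply twice the Balog--Szemer\'edi--Gowers theorem, in the form that retains a positive proportion of $G$ \cite[Thm.~A.1]{Ren}. We may then assume that $|A+B|$ and $|A+\lambda B|$ are $O(n)$. By the Pl\"unnecke--Ruzsa inequalities and Freiman's theorem \cite{TV}, translates of $A$, $B$ and $\lambda B$ lie in one proper generalized arithmetic progression of bounded rank and size $O(n)$.

By pigeonhole there is a nonzero $u\in B-B$ such that translation by $u$ or by $\lambda u$ moves only $o(n)$ elements out of the progression. So for each fixed $N$, some translate of the array $(iu+i'\lambda u,ju)$, $0\le i,i',j<N$, has $\Omega(N^3)$ of its entries in $G$, with a constant independent of $N$. The multidimensional Szemer\'edi theorem \cite{FK} now gives, for any fixed $m$, numbers $x,y$ and $v\ne0$ with
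\[
(x+iv+i'\lambda v,\;y+jv)\in G\qquad(0\le i,i',j\le m).
\]

Return to the real plane. Taking $i'=0$ gives collinear triples $a_i,b_j,c_{i+j}$ in $P_1\times P_2\times P_3$. The nine points $a_{i+e},b_{j+e},c_{i+j+e}$ with $e=0,\pm1$ form a set $H(i,j)$ that is the intersection of two triples of lines. By Chasles's theorem, a cubic through eight of them contains the ninth. Choose a cubic through $a_3$ and eight points of $H(1,1)$. Use $H(1,1)$, $H(2,1)$, $H(1,2)$, and then $H(s-1,2)$, $H(s,1)$, $H(1,s)$ for $s=3,\dots,m-1$. The cubic thus contains all the $a_i$ and $b_j$, and $c_1,\dots,c_{m+1}$.

For large $m$ one of our triples avoids all linear components of the cubic, since each line holds fewer than $r$ points. So the cubic is irreducible. Taking $i=0$ gives in the same way an irreducible cubic for the classes $1,2,4$. Both contain $b_0,\dots,b_m$, so they coincide. But then the block at $(x,y+v)$ consists of four collinear points on an irreducible cubic. \done

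\head{Infinitesimal configurations.}
Let $\F$ be an ultrapower of $\C$, and write $\bar a$ for the standard part of $a$. The finite elements form a valuation ring. We write $\|\cdot\|$ for the valuation, so $\|a\|<1$ means that $a$ is infinitesimal. A sequence of complex realizations of one design gives a realization over $\F$, and all realizations over $\F$ arise in this way.

Given a finite set of crossings in $\F^2$, a {\em node\/} is the smallest closed ball for $\max(\|X\|,\|Y\|)$ containing some nonempty subset of them. Nodes are nested or disjoint. If a node of positive radius is translated and dilated to the unit ball, its {\em children\/} (the maximal smaller nodes) correspond to the standard parts of the crossings in it. Two lines whose directions have different standard parts cross inside any ball that they both meet. We shall often use this fact:
\begin{equation}\label{peel}
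\text{if }0\le Z_j\le L_j^2\text{ and }\textstyle\sum L_j\le n,\text{ then }\max Z_j\ge\bigl(\sum Z_j/n\bigr)^2 .
\end{equation}

Some classes are {\em narrow\/} if the lines of class $i$ are within an angle $\theta$ of a direction $e_i$, where the $e_i$ are distinct and $\theta$ is small enough in terms of their separation. Over $\F$ this refers to standard parts.

\stm{Lemma 3}{Let a dense sequence be realized in $\F^2$ with classes $1,2,3$ narrow. Suppose that the directions of class $4$ differ in standard part from those of class $1$. Then there is a refinement in which, after translation and dilation, the vertices are finite and the standard parts of the lines form a complex realization.}

\pf Form nodes from the crossings among classes $1,2,3$. Let $m_i(B)$ count the lines of class $i$ that meet a node $B$, and put $s=m_1m_2$ and $\Phi=(m_1m_2m_3)^{2/3}$. Then $B$ holds at most $\Phi(B)$ vertices. Over disjoint nodes we have $\sum m_im_j\le n^2$ for $ij=12,13,23,14$. If $B$ holds a vertex, its {\em successors\/} are the maximal nodes $B'\subset B$ with $s(B')\le s(B)/2$. We claim that for some absolute $c_0>0$,
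\begin{equation}\label{deficit}
\textstyle\sum_{B'}\Phi(B')\le(1-c_0)\Phi(B).
\end{equation}

Take $e_1,e_2,e_3$ to be the directions of $Y=0$, $X=0$, $X=Y$, and suppose there are counterexamples with $c_0,\theta\to0$. Let $\nu_{ij}$ be the uniform probability measure on the crossings of classes $i,j$ in $B$. Then $\sum_{B'}(\nu_{12}\nu_{13}\nu_{23})^{1/3}(B')\to1$. By the inequality of the means, the three measures induce measures on the set of successors that have mass $1-o(1)$ and differ by $o(1)$. In particular no point has $\nu_{12}$-mass $0.9$ or more. Normalize so that the Euclidean unit ball is a smallest Euclidean ball with $\nu_{12}$-mass at least $0.9$. No successor contains all finite points, so each has a single standard part in $\PP^2(\C)$. The standard parts of the three measures therefore have a common weak limit $\nu$, with $\nu(\C^2)\ge0.9$.

In the limit each class is a parallel family. So $X$, $Y$, $X-Y$ are pairwise independent under $\nu$ conditioned on $\C^2$. The modulus of the characteristic function of each is then the product of the other two, which forces all three to be constant. Let $a_i\ge0.9$ be the limiting proportion of the lines of class $i$ that do not escape to infinity. From $\nu_{12}$, the point at infinity of $e_1$ has $\nu$-mass at least $a_1(1-a_2)$. From $\nu_{23}$ it has mass at most $(1-a_2)(1-a_3)$. Hence $a_2=1$, and likewise $a_1=1$. So $\nu$ is a point mass, contrary to the normalization. This proves (\ref{deficit}).

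Starting from the largest node, take successors repeatedly. By (\ref{deficit}), generation $J$ holds fewer than half the vertices for some fixed $J$. At most one vertex of each node is in no successor, and each generation has at most $n^2/M$ nodes with $s>M$. So in some fixed generation a positive proportion of the vertices lie in nodes with bounded $s$. Take the first such generation and mark these vertices. All but $o(n^2)$ of them lie in nodes of the previous generation with $s\to\infty$. By averaging, one such node $B$ holds $\Omega(m_1m_2+m_1m_3+m_2m_3+m_1m_4)$ marked vertices. It holds at most $m_im_j$ for each $i\ne j$, so it holds $\Omega(m^2)$, where $m=\sum m_i(B)\to\infty$.

The nodes in $B$ with $s>s(B)/2$ form a chain $B=B_0\supset B_1\supset\cdots$, and each successor is a child of some $B_j$. Let $L_j$ lines meet $B_j$ but not $B_{j+1}$, the latter being empty at the end of the chain. A vertex of $B_j\setminus B_{j+1}$ is on two of these lines. By (\ref{peel}), one $B_j$ has $\Omega(m^2)$ marked vertices in children with bounded $s$. Make $B_j$ the unit ball and keep one vertex from each such child. We still have $\Omega(m^2)$ vertices, now with distinct standard parts.

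A complex line differs in direction from all of class $1$ or all of class $2$, so it contains at most $m$ of these standard parts. Discard the lines with fewer than $c'm$ of our vertices, for a small constant $c'$. Then only $O(1)$ lines share any standard part, and only $O(m)$ blocks contain two such lines. Keeping one line at random for each standard part gives the refinement. \done

\stm{Lemma 4}{In a dense sequence realized in $\F^2$, only $o(n^2)$ blocks have a cross-ratio with standard part $0$, $1$ or $\infty$.}

\pf Suppose otherwise, and write $x_i$ for the slopes of a block. After renaming, in $\Omega(n^2)$ blocks the smallest closed ball containing $x_1,x_2$ omits $x_3,x_4$. For each line of class $1$, at most $\eps n$ lines of class $2$ make this ball contain fewer than $\eps n$ slopes. So one slope, which we move to $0$, is in the ball for $\Omega(n^2)$ blocks. For these $\max(\|x_1\|,\|x_2\|)<\min(\|x_3\|,\|x_4\|)$. By the same count, for most of them $\Omega(n)$ slopes have valuation at least the left side and less than the right. So $\Omega(n^2)$ blocks share a separating threshold. After rescaling, classes $1,2$ have infinitesimal slopes and classes $3,4$ have infinite slopes. Call these lines horizontal and vertical.

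Form nodes from the horizontal--vertical crossings. Let $m_h,m_v$ count the lines of each kind meeting a node, and put $s=m_hm_v$. There are $\Omega(n^3)$ pairs of distinct vertices on a common line of class $2$. A node holds at most $\min(m_h,m_v)^2$ vertices, hence at most $s^{3/2}$ pairs. So at most $\sqrt\kappa\,n^3$ pairs lie in nodes with $s\le\kappa n^2$. Fix a small $\kappa$. The other nodes form a union of at most $1/\kappa$ chains.

For such a chain define $L_j$ as in the last proof. A vertex of $B_j\setminus B_{j+1}$ has both its horizontal lines or both its vertical lines among these $L_j$. So $B_j$ is the smallest node for at most $2nL_j^2$ pairs. By (\ref{peel}), one node is the smallest node for $\Omega(n^3)$ pairs. Make it the unit ball. The abscissas $X,X'$ of such a pair then have different standard parts.

If $n_\xi$ vertical lines have standard part $X=\xi$, at most $n_\xi^2$ vertices have $\bar X=\xi$. Thus all but $\eps n^2$ vertices of the node use one of $1/\eps$ values of $\xi$. Let $p_2$ be the common line of a pair, and $p_1,p_1'$ its lines of class $1$. Order the pair so that $\|x_1'-x_2\|\le\|x_1-x_2\|$. We may assume that $\bar X=0$ and $\bar X'=1$ for $\Omega(n^3)$ pairs. The difference of the ordinates of $p_1$ and $p_1'$ at abscissa $1$ is
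\[
\Delta=(x_1-x_2)(1-X)-(x_1'-x_2)(1-X').
\]
Hence $\|x_2-(x_1-\Delta)\|<\|x_1-x_2\|=\|\Delta\|$, and $x_1-\Delta$ depends only on $p_1,p_1'$. Use Cauchy--Schwarz to take two choices of $p_2$ for the same $p_1,p_1'$, and fix one of them. This gives a number $a$ with $\|x_2-a\|<\|x_1-x_2\|$ on $\Omega(n^2)$ blocks.

Repeat the argument on these blocks with classes $1,2$ exchanged. We get $b$ with $\|x_1-b\|<\|x_1-x_2\|$ on $\Omega(n^2)$ of them. Replace each slope $x$ by $(x-a)/(b-a)$. The four classes now have slopes with standard parts $1,0,\infty,\infty$. Lemma~3 applies, but the last two lines of any block have the same standard part. This is a contradiction. \done

\head{Narrow configurations.}

\stm{Lemma 5}{{\rm(a)} Let a dense sequence be realized in the plane over a field with an absolute value, with cross-ratios bounded away from $0,1,\infty$. After a linear change of coordinates, a positive proportion of the blocks have their four directions at mutual chordal distances $\Omega(1)$.

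{\rm(b)} Every dense sequence of plane realizations over $\R$, $\C$ or $\F$ has a refinement in which, after a linear change of coordinates, all four classes are narrow.}

\pf (a) Let $\rho$ be the least distance between two slopes of a block. By the bound on cross-ratios, three of the slopes, say $x_1,x_2,x_3$, are within $O(\rho)$ of one another. As in Lemma~4, one slope, which we move to $0$, is within $O(\rho)$ of $x_1$ for a positive proportion of the blocks. In such a block two of $|x_1|,|x_2|,|x_3|$ are comparable to $\rho$. Apply (\ref{peel}), with $L_j$ counting the slopes for which $\log|x|$ is within a suitable constant of $j$; here $\sum L_j=O(n)$. It shows that $\rho$ is comparable to one number for a positive proportion of the blocks. Rescale to make that number $1$.

(b) Over $\R$ or $\C$, half of the blocks have cross-ratios bounded away from $0,1,\infty$. Otherwise Lemma~1 would give, for each large $R$, a fixed subdesign with at most $R$ points and $\Omega(R^2)$ blocks whose cross-ratios all degenerate along a subsequence. As $R\to\infty$ this contradicts Lemma~4. Now use (a), cover the projective line by small discs, and apply pigeonhole. Since this holds for every dense sequence, the constants depend only on the density. The statement over $\F$ follows. \done

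In a narrow realization in $\R^2$ or $\C^2$, let $B(z,t)$ be the closed Euclidean ball. Let $m_i(z,t)$ count the lines of class $i$ that meet it, and put $m=\sum m_i$. There is $K\ge2$, depending on the $e_i$, such that lines of different classes meeting $B(z,t)$ cross in $B(z,Kt)$. We require $\theta\le1/(100K)$. Let $\Cr(Q)$ count the crossings in a set $Q$.

We need a consequence of Besicovitch's covering theorem. For finite measures $\mu,\nu$ on a Euclidean space of bounded dimension, the centres of balls $B$ with $\mu(B)<\alpha\nu(B)$ form a set of $\mu$-measure $O(\alpha|\nu|)$, where $|\nu|$ is the total mass. We call this the {\em maximal inequality}.

\stm{Lemma 6}{Suppose that the vertices of a narrow realization lie in a convex set $Q$, and that $|Z|\ge\beta\Cr(Q)$. For each $\eps>0$ there is $M=M(\beta,\eps,K)$ such that all but $\eps|Z|$ vertices $z$ satisfy
\begin{equation}\label{doubling}
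m(z,2t)\le M\min_im_i(z,t),\qquad m(z,t)^2\le M\,|Z\cap B(z,t)|
\end{equation}
whenever $B(z,64Kt)\subset Q$.}

\pf Say that a vertex $z\in Z'\subset Z$ is {\em supported\/} by $Z'$ if the following holds for each of its four lines $q$ and each ball $B(z,t)\subset Q$: in that ball, the blocks of $Z'$ using $q$ number at least $\alpha$ times the crossings using $q$. By the maximal inequality on each line, only $O(\alpha\Cr(Q))$ vertices of $Z'$ fail. Let $Z_1$ be the vertices supported by $Z$, and $Z_2$ those of $Z_1$ supported by $Z_1$. For small $\alpha$, $Z_2$ omits at most $\eps|Z|/2$ vertices.

Let $i\ne j$. Looking along a line of a third class through $z'\in Z_1$, we get
\[
m_i(z',Kt)\ge\alpha\,m_j(z',t).
\]
Now let $z\in Z_2$, and let $q$ be its line of class $i$. There are at least $\alpha m_j(z,t)$ vertices of $Z_1$ on $q$ within $Kt$ of $z$. A proportion $\Omega(K^{-4})$ of them are within $t/(8K)$ of one of them, $z'$. Their lines of class $j$ are distinct, so $m_i(z',t/8)=\Omega(\alpha^2K^{-4}m_j(z,t))$. The lines counted on the left are nearly parallel to $q$, and so pass within $t/4$ of $z$. Thus $m_i(z,t/4)=\Omega(\alpha^2K^{-4}m_j(z,t))$ for all $i\ne j$. Two applications give the first inequality.

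By the maximal inequality in the plane, for small $\alpha$ all but $\eps|Z|/2$ vertices also have $|Z\cap B(z,t)|\ge\alpha\Cr(B(z,t))\ge\alpha\,m_1(z,t/K)\,m_2(z,t/K)$ whenever $B(z,t)\subset Q$. This gives the second. \done

In particular, only $O(1)$ lines pass through such a vertex.

\head{Flat classes.}
A class is {\em flat\/} in a realization if some hyperplane contains that class and no other point. In the plane, a collinear class becomes flat when we delete at most one block and the points in no block. A class is {\em almost flat\/} in a plane realization over $\F$ if there are linear forms $w,w'$ with $\|w'\|<\|w\|$ at the points of that class and at no others. A flat class is almost flat.

\stm{Lemma 7}{{\rm(a)} A dense sequence of plane realizations over $\F$ has a refinement with complex plane realizations in which every almost flat class has become flat.

{\rm(b)} Suppose that some classes of a dense sequence lie on curves of bounded degree in complex plane realizations. Then there is a refinement with complex realizations in which each of these classes is dual to a parallel family.}

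\pf (a) Apply Lemmas 5(b) and 3. Scale the points and the forms $w,w'$ to be finite with nonzero standard parts. The class is now defined by $\|w'/w\|<\gamma$ for some $\gamma$. Discard the at most two blocks whose standard parts lie on $\bar w=0$ or on $\bar w'=0$. On any other block, each form is infinitesimal at no more than one point. So $\|w'/w\|=1$ at two points of the block, whence $\gamma\le1$. Thus $\bar w'$ vanishes exactly on the class.

(b) Make the realizations narrow, with no $e_i$ vertical. The lines $Y=xX+y$ of a class in question satisfy $f(x,y)=0$, with $\deg f\le D$. Consider the lines with $f(x,y)=0$ whose slope $x$ is in $\{0,\dots,D+1\}$ and has $f(x,\cdot)\not\equiv0$. Let $\Xi$ be the set of their intersection points, taken over all the classes in question. It has bounded size.

Fix a large $R$. By Lemma~6 with $Q=\C^2$, half of the vertices $z$ satisfy (\ref{doubling}), and so have a radius $t(z)$ with $R/M\le m(z,t(z))\le R$. For fixed $L$, only $O(1)$ of them are within $Lt(z)$ of a given point: all of these lie in $B(z,2Lt(z))$ for the farthest such $z$. So we can choose $z$ with $\operatorname{dist}(z,\Xi)/t(z)\to\infty$. Move $B(z,t(z))$ to the unit ball, and keep its $\Omega(R^2)$ blocks. As $n\to\infty$ we obtain a realization over $\F$ of a fixed design, and $\Xi$ has no finite point.

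Scale the transformed $f$ to have a nonzero standard part $\bar f$. If $\bar f$ involved $y$, then $\bar f(x,\cdot)$ would be nonconstant for two values $x\in\{0,\dots,D+1\}$. Each $f(x,\cdot)$ would then have a finite root, giving a finite point of $\Xi$. So $\bar f$ involves only $x$, and the slopes of the class have at most $D$ standard parts. Select one by pigeonhole, let $R\to\infty$, and apply Lemma~3. \done

\stm{Lemma 8}{No dense sequence has complex realizations with two flat classes.}

\pf Let classes $3,4$ be flat. Project to the plane by the two linear forms and a generic third. Dually, we may take these classes to be horizontal and vertical. So the vertices lie in an $n\times n$ Cartesian product, and $\Omega(n)$ lines of class $1$ contain $\Omega(n)$ vertices each. By a theorem of Elekes \cite{Elekes}, $\Omega(n)$ of these lines are parallel or concurrent.

[Over $\C$ one may argue as follows. Regard the lines as affine maps $g$. By Cauchy--Schwarz, $\Omega(n^2)$ of the quotients $g^{-1}g'$ contain $\Omega(n)$ points of a fixed $n\times n$ product. By the complex Szemer\'edi--Trotter theorem \cite{Toth} they take $O(n)$ values. So $g_1^{-1}g_2=g_3^{-1}g_4$ has $\Omega(n^3)$ solutions. If at most $m$ of the lines are parallel or concurrent, it has $O(m^{1/2}n^{5/2}+mn^2)$ by \cite{PRRW}.]

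Thus class $1$ is collinear in a refinement, and likewise class $2$. Lemma~7(b) makes all four classes parallel families, contrary to Lemma~2. \done

There are now two cases, which we treat together.

{\em Case I: some dense sequence has complex realizations with a flat class.} Number that class $4$. Call a realization {\em admissible\/} if class $4$ is flat, and call classes $1,2,3$ {\em free}.

{\em Case II: there is no such sequence.} Call all realizations admissible and all classes free.

In either case, no dense sequence has admissible complex realizations with a flat free class. Write $P=P_1\cup P_2\cup P_3$. A set {\em splits\/} a block if it contains some but not all of the block's three points in $P$.

\stm{Lemma 9}{Consider a dense sequence with admissible realizations. The following bounds hold uniformly.

{\rm(a)} Over $\C$, a subspace splits $o(n^2)$ blocks.

{\rm(b)} In the plane over $\C$, only $o(n^2)$ blocks have a free point on a given curve of bounded degree.

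{\rm(c)} In the plane over $\F$, the lines with slopes in a given ball split $o(n^2)$ blocks.}

\pf (a) The subspace contains just one point of each block it splits. A generic hyperplane through it would make a free class flat in a refinement. Part (b) follows from Lemma~7(b). For (c), Lemma~4 disposes of the blocks with exactly two slopes in the ball. A dense set of split blocks with one or three slopes in the ball would make a free class almost flat, and Lemma~7(a) applies. \done

\head{Patches.}
Take a dense sequence with admissible complex realizations. Apply Lemma~5(b) to its original real realizations, and fix the resulting $e_i$ and $\theta$. A {\em system\/} is a design that has an admissible complex realization, together with a real plane realization that is narrow for these $e_i,\theta$, and a square $Q$ containing the vertices. Its {\em ratio\/} is $|Z|/\Cr(Q)$. Let $\beta>0$ be the supremum of the limiting ratios of dense sequences of systems.

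A {\em patch}, with parameters $c,R$, is a system with at most $R$ points and at least $cR^2$ blocks, such that each point of $P_4$ is in at least $c|P|$ blocks, and each $C\subset P$ splits at least $c|C||P\setminus C|$ blocks. We keep $c$ fixed and take $R$ large. Then every point of a patch is in $\Omega(R)$ blocks, and the ratio is at most $\beta+o(1)$. Moreover,
\begin{equation}\label{conn}
\text{if $C\subset P$ splits $o(R^2)$ blocks, then }\min(|C|,|P\setminus C|)=o(R).
\end{equation}

\stm{Lemma 10}{There are a function $\eps\mapsto\eps'>0$ and, for each small $\tau>0$, a number $c>0$ with the following property. Take a dense sequence of systems with ratios at least $\beta-\tau$. Fix a large $R$, and let $n$ be large.

{\rm(a)} All but $\tau|Z|$ blocks can be divided among a family $\cP$ of subsystems that are patches. The patches of ratio below $\beta-\sqrt\tau$ hold $O(\sqrt\tau|Z|)$ blocks.

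{\rm(b)} Suppose that $\tau\le\eps'$, and that $\cP'\subset\cP$ holds all but $\eps'|Z|$ blocks. Call $C\subset P$ {\rm closed} if each patch of $\cP'$ lies on one side of $C$, apart from at most $c\tau R$ points of $P$. Then patches of $\cP'$ holding all but $\eps|Z|$ blocks can be divided into $O(1)$ groups, so that no closed set separates two patches of a group.}

\pf For a small constant $\gamma$ put $T(z)=\min\{t:m(z,t)>\gamma n\}$, a $1$-Lipschitz function. Let $K_1=1000K^2$. We first show that $B(z,K_1T(z))\subset Q$ for all but $\tau|Z|/4$ vertices, if $\gamma$ is small enough.

Apply Lemma~6 to the whole plane. All but $\tau|Z|/8$ vertices satisfy (\ref{doubling}) for all $t$, with a constant $M'$ that depends on $\tau$ and the sequence. Suppose that such a vertex has $B(z,K_1T(z))\not\subset Q$. Some class is transverse to the offending side of $Q$. So at least $\gamma n/M'$ lines cross the line of that side inside $B(z,K_2T(z))$, for a constant $K_2$. A disjoint family of these balls thus has at most $4M'/\gamma$ members. By Vitali's lemma the triples of such a family cover all the vertices in question, and each triple holds $O(\gamma^2n^2)$ vertices. The total is $O(\gamma n^2)$, as required.

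Call a vertex {\em $M$-regular\/} if $B(z,K_1T(z))\subset Q$ and (\ref{doubling}) holds for $t\le8KT(z)$. Apply Lemma~6 to $Q$. For each $\eps_0$, all but $(\eps_0+\tau/4)|Z|$ vertices are $M$-regular, where now $M=M(\beta/2,\eps_0,K)$ does not depend on the sequence.

A {\em cell\/} is a maximal half-open dyadic square whose concentric triple meets at most $R$ lines. An $M$-regular vertex $z$ lies in a cell inside $Q$. If its side is $s$, then $m(z,s)\le R<m(z,6s)$. So $B(z,s/10)$ holds $\Omega_M(R^2)$ vertices. If two such balls meet, then $s'>s/10$, since otherwise $B(z',6s')\subset B(z,s)$. Taking one ball for each cell thus gives bounded overlap. Hence only $O_M(|Z|/R^2)$ cells contain $M$-regular vertices.

(a) Take $\eps_0=\tau/4$, and consider the subdesign formed by the vertices in each such cell. If a set $C\subset P$ violates the definition of a patch, delete the blocks it splits and divide the subdesign in two, copying $P_4$ to both pieces. If a point of $P_4$ violates the definition in a piece, delete it from that piece. Repeat as long as possible. Each step deletes at most $c$ blocks for each pair of points that it separates, so the cell loses at most $cR^2$ blocks. The final pieces with fewer than $cR^2$ blocks hold at most $\sqrt c\,R^2$ blocks in all, since a piece has at most $|P|^2$. Let $\cP$ consist of the other pieces, each with its cell as square. For small $c$ they hold all but $\tau|Z|$ blocks.

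A patch {\em accounts for\/} the crossings of its own lines in its cell. No crossing is accounted for twice. Since $\Cr(Q)\le|Z|/(\beta-\tau)$, the sum over patches of
\[
(\beta+o(1))(\text{crossings accounted for})-(\text{blocks})
\]
is $O(\tau|Z|)$, and its terms are nonnegative. This gives the second assertion.

(b) By the same comparison, $\cP'$ accounts for all but $O(\eps'|Z|)$ crossings in $Q$. Take $\eps_0=\eps/4$, with its constant $M$. Call an $M$-regular vertex $z$ {\em good\/} if it belongs to a patch of $\cP'$ with at least $\kappa R$ points of $P$, and every ball $B$ centred at $z$ holds at most $\sqrt{\eps'}\,|Z\cap B|$ unaccounted crossings of $Q$. In any cell, the patches with fewer than $\kappa R$ points of $P$ hold at most $\kappa R^2$ blocks. So by the count of cells and the maximal inequality, all but $\eps|Z|$ vertices are good, provided $\kappa$ and then $\eps'$ are small in terms of $\eps$.

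Let $z$ be good and $C$ closed. Let $t_0=\min\{t:m(z,t)>R\}$ and $t_0\le t\le2T(z)$. A cell meeting $B(z,Kt)$ has side less than $(K+1)t$, since its triple cannot contain $B(z,t)$. So it lies in $B(z,4Kt)$. At most $m(z,4Kt)^2/(cR^2)$ patches have such cells, and each patch of $\cP'$ accounts for at most $c\tau R^2$ crossings between $C$ and $P\setminus C$. Hence $B(z,Kt)$ holds at most
\[
(\sqrt{\eps'}+\tau)\,m(z,4Kt)^2
\]
such crossings. Any two lines of different classes that meet $B(z,t)$ cross there. By (\ref{doubling}), all but a proportion $\delta$ of the lines of $P$ meeting $B(z,t)$ are therefore on one side of $C$. Here we can make $\delta$ as small as we wish in terms of $M$ and $\kappa$, by the choice of $\eps'$.

By (\ref{doubling}) this side does not change when $t$ is at most doubled, so it is independent of $t$. It is also the side of the patch of $z$. Indeed that patch has at least $\kappa R$ lines of $P$, all meeting $B(z,2t_0)$, while $m(z,2t_0)\le M^2R$.

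Finally choose a maximal set of good vertices $z_j$ for which the balls $B(z_j,T(z_j)/10)$ are disjoint. Each ball holds $\Omega(n^2)$ vertices, so there are $O(1)$ of them. For each good $z$, maximality and the Lipschitz property give a $j$ with
\[
B(z_j,T(z_j)/2)\subset B(z,T(z))\subset B(z_j,2T(z_j)).
\]
Then $z$ and $z_j$ select the same side of every closed set. Group the patches of the good vertices according to $j$. \done

\head{The dimension of a patch.}
From now on, dimensions are those of vector spaces. We need an approximate Sylvester--Gallai theorem for subspaces.

\stm{Lemma 11}{Let $V_p$ be $n$ subspaces of dimension $m$ in a complex vector space. Suppose we are given triples of them, each pair being in at most two triples. Suppose that for each triple, the space of relations $v+v'+v''=0$ projects to a subspace of dimension at least $0.9m$ in each member. Then for any $\sigma>0$ there is a subspace $H$ of dimension at most $m/\sigma$ such that, in all but $10\sigma n^2$ triples, every member meets $H$ in dimension more than $m/2$.}

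\pf Choose $H$ to maximize $\sum\dim(V_p\cap H)-\sigma n\dim H$. Then $\dim H\le m/\sigma$. The images $W_p$ in $W=(\sum V_p)/H$ satisfy $\sum\dim(W_p\cap U)\le\sigma n\dim U$ for every subspace $U$.

Fix an inner product on $W$, and consider
\[
\Psi(A)=\textstyle\sum_p\log\det(A|W_p)-2\sigma n\log\det A
\]
on the positive definite Hermitian forms $A\le I$. Take a sequence of such forms with convergent eigenbases and eigenvalues $\lambda_1\le\lambda_2\le\cdots$. Let $U_j$ be the limit of the span of the first $j$ eigenvectors. By Cauchy--Binet, $\det(A|W_p)$ is at least a constant times the product of the $\lambda_j$ at which $\dim(W_p\cap U_j)$ jumps. Partial summation gives $\Psi(A)\ge-\sigma n\log\det A-O(1)$. So $\Psi$ attains a minimum.

Use the minimizer as inner product, and let $\Pi_p$ be the orthogonal projection to $W_p$. Differentiating in the directions that decrease $A$ gives $\sum\Pi_p\le2\sigma nI$. Hence $\sum_{p,q}\operatorname{tr}\Pi_p\Pi_q\le2\sigma n^2m$.

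If a triple has a member with $\dim W_p\ge m/2$, its three images have a space of relations of dimension at least $0.4m$. The Gram matrix $G$ of their orthonormal bases then has nullity at least $0.4m$. So the sum of $\operatorname{tr}\Pi_p\Pi_q$ over its ordered pairs, which is $\operatorname{tr}(G-I)^2$, is at least $0.4m$. There are thus at most $10\sigma n^2$ such triples. \done

By Lemma~9(a) and (\ref{conn}), a subspace contains $o(R)$ or all but $o(R)$ points of $P$ in an admissible complex realization of a patch. In the second case each point of the patch is in a block with two other points of the subspace. Therefore
\begin{equation}\label{spread}
\text{a subspace contains the whole patch or only $o(R)$ points of $P$.}
\end{equation}
With Lemma~11 for $m=1$, this shows that a patch spans $O_c(1)$ dimensions.

Let $d(\tau)$ be the supremum of the integers $d$ with this property: some dense sequence of systems with ratios at least $\beta-\tau$ has admissible complex realizations in which each subspace of dimension less than $d$ contains $o(n^2)$ blocks. Clearly $d(\tau)\ge3$, and $d(\tau)$ does not increase as $\tau$ decreases.

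It is finite for small $\tau$. To see this, apply Lemma~10(b) with $\eps=1/2$ and $\cP'=\cP$. Subspaces are closed by (\ref{spread}), so the span of a patch contains its whole group, and some group has $\Omega(n^2)$ blocks. Thus $d(\tau)$ has a constant value $d$ for $\tau\le\tau_0$, say.

Call a patch {\em tight\/} if its ratio is at least $\beta-\tau_0/2$. By (\ref{spread}) and the definition of $d$, for large $R$ an admissible realization of a tight patch spans at most $d$ dimensions.

\head{Patches are rigid.}

\stm{Lemma 12}{For fixed $c$ and large $R$, a tight patch has only finitely many admissible realizations spanning $\C^d$, up to projective equivalence. Each is equivalent to one defined over a number field.}

\pf By (\ref{spread}), each such realization contains a {\em frame}, that is, $d+1$ points in general position. The realizations that put a given frame in standard position form a constructible set defined over the rationals. It suffices to show that this set is finite.

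Suppose not, for a sequence of patches with $R\to\infty$. Then each has a nonconstant admissible realization over the function field $F$ of a smooth projective complex curve $\Gamma$. The {\em height\/} of a projective point over $F$ is the degree of the pullback of $\cO(1)$ to $\Gamma$. Let $h>0$ be the greatest height of a point of the patch, in the coordinates given by any of its frames. We shall show that $h=o(h)$.

As an abstract field $F$ embeds in $\C$. Evaluation along a sequence tending to $b\in\Gamma$ embeds it in $\F$, with $\|\cdot\|$ measuring the order of vanishing at $b$. So all of Lemma~9 is available. We may replace $\Gamma$ by finite covers, since these multiply all heights by the same factor.

{\em Step 1: the relations within most blocks have height $o(h)$.}
Project to the plane by three generic constant forms in the coordinates of a frame. In Case~I, replace the first by a form $w$ of height $O(h)$ that vanishes exactly on $P_4$. This gives an admissible plane realization with heights $O(h)$, and with the same linear relations within blocks.

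For each $b\in\Gamma$ and integer $t\ge1$, the classes of points that agree to order $t$ at $b$ are the {\em clusters}. We keep those with at least two points, and count them separately for each $(b,t)$. Two points share $O(h)$ clusters. Under projection from a generic constant point, a cluster is the set of points with slopes in a ball. By Lemma~9(c) and (\ref{conn}), a cluster contains either $o(R)$ points of $P$ or all but $o(R)$. Call it {\em minor\/} or {\em major\/} accordingly. Counting pairs shows that there are $O(h)$ major clusters.

We claim that the minor clusters contain, in total, $o(R^2h)$ pairs of points of different classes. Only $O(h/\kappa^2)$ of them have $\kappa R$ or more points of $P_4$, and each contains $o(R^2)$ such pairs. Letting $\kappa\to0$ slowly, we may restrict attention to {\em small\/} clusters, with $o(R)$ points in all.

Fix $D$, put $N=\binom{D+2}{2}$, and choose $N$ free points independently at random. Form the determinant of the monomials of degree $D$ at these points. If it is nonzero, it has $O(NDh)$ zeros on $\Gamma$. Its order at $b$ is at least the number of clusters at $b$ containing exactly two of the sample points, as we see by subtracting rows in disjoint pairs. Condition on two sample points being given distinct points of a small cluster. With probability $1-o(1)$ no other sample point is in that cluster. With probability $1-o(1)$ the determinant is also nonzero, since by Lemma~9(b) a curve of degree $D$ contains $o(R)$ free points. Taking expectations, a pair of distinct free points shares on average $O(NDh/N^2)=O(h/D)$ small clusters. As $D$ is arbitrary, this proves the claim for free pairs.

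In Case~I it remains to count the pairs that involve $P_4$. A point $p\in P$ is in only $O(h)$ clusters that meet $P_4$, since each contributes to a zero of $w(p)$. If small, each of these has $o(R)$ points. The claim follows.

Represent the points locally at $b$ by vectors that are regular and nonzero there. In the relation among three points $p,q,q'$ of a block, the order of the coefficient of $p$ is the number of clusters at $b$ containing $q$ and $q'$, up to a common constant. Now multiply the vector of each $p$ by a local parameter, once for each major cluster at $b$ that omits $p$. The orders of the three coefficients then differ by at most a constant times the number of clusters at $b$ that are minor and contain two points of the block, or major and omit two. A major cluster omits two points of only $o(R^2)$ blocks. So, after we discard $o(R^2)$ blocks, these differences summed over $b$ are at most some $g_0=o(h)$ for each block.

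Fix a vector $\mathbf p\in F^d$ for each point. The local vectors differ from its projection by a divisor $E_p$. Summing over $b$ shows that $\deg E_p$ varies by at most $g_0$ within a block. Fix $b_0\in\Gamma$. By Riemann--Roch, for any $\ell$ the divisor $\ell(E_p-(\deg E_p)b_0)$ differs from the divisor of some $f_p\in F$ by at most twice the genus, in total absolute multiplicity. Take $\ell$ large, pass to a cover, and replace $\mathbf p$ by $f_p^{1/\ell}\mathbf p$. The relation among any three vectors of a remaining block now has height at most $g$, a positive integer with $g=o(h)$.

{\em Step 2: most points lift to points of height $o(h)$.}
For a set $A$ of points, let $\cK_A\subset\cO_\Gamma^A$ be the subbundle of linear relations among their vectors. Let $\mu(A)$ be the greatest slope (degree over rank) of a nonzero subbundle, or $-\infty$ if $\cK_A=0$. A relation of height $y$ spans a line subbundle of degree $-y$. Harder--Narasimhan filtrations are preserved by covers in characteristic zero, so we may assume that all the $\cK_A$ have integral Harder--Narasimhan slopes.

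Twist all their graded pieces to slope $0$ by multiples of $b_0$, and take the direct sum of these with $\cO_\Gamma$. This bundle is semistable. By Faltings's criterion \cite{Faltings}, for any semistable bundle there is a nonzero bundle $\cM$ whose tensor product with it has $H^0=H^1=0$. Take such an $\cM$, of rank $\rho$, and put $\cM'=\cM(10gb_0)$ and $m=10g\rho$. Then $h^0(\cM')=m$, and $H^0(\cK_A\otimes\cM')=0$ whenever $\mu(A)\le-10g$.

Let $V_p=H^0(\cM')\,\mathbf p$, a complex subspace of the generic fibre of $\cM^d$. The space of relations among the $V_p$ with $p\in A$ is $H^0(\cK_A\otimes\cM')$. For three points of a remaining block it has dimension at least $9g\rho=0.9m$ by Riemann--Roch, and it injects into each $V_p$. Apply Lemma~11 to the triples of classes $1,2,3$ and $1,2,4$. After discarding $O(\sigma R^2)$ more blocks and the points in no block, we find that any $N=\lceil2/\sigma\rceil$ of the $V_p$ are dependent. So any $N$ remaining points have $\mu>-10g$.

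Put $y_j=4^{N-j}\cdot10g$. Choose a set $A$ of remaining points, of the largest size $j<N$ for which $\mu(A)<-y_j$; the empty set qualifies. For any other remaining point $p$, the bundle $\cK_{A\cup\{p\}}$ has a subbundle of slope at least $-y_{j+1}$. That subbundle has rank $1$. Otherwise the kernel of its map to $\cO_\Gamma$ by the coefficient of $p$ would have slope at least $-2y_{j+1}$, contrary to the choice of $A$. For the same reason this coefficient is nonzero. Hence
\[
\mathbf p=\textstyle\sum_{a\in A}c_a(p)\,\mathbf a,
\]
where $(1:c(p))$ has height at most $y_{j+1}$. For $p\in A$ let $c(p)$ be the corresponding unit vector.

The vectors $c(p)\in F^A$ satisfy the relations of each remaining block. If not, substitution would give a nonzero relation among $A$ of height at most $g+3y_{j+1}\le y_j$. So they form an admissible realization of the remaining subdesign, which maps linearly to the old one. Let $\sigma\to0$ slowly. The lift then has heights $o(h)$ and includes all but $o(R^2)$ blocks.

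{\em Step 3.}
The remaining subsystems have ratio at least $\beta-\tau_0$. By the definition of $d$, some subspace $U$ of dimension at most $d$ contains $\Omega(R^2)$ lifted blocks. We may take $U$ to be spanned by lifted points. By Lemma~9(a) and (\ref{conn}), it contains the lifts of all but $o(R)$ points of $P$. By (\ref{spread}) it maps onto $F^d$, hence isomorphically.

In the coordinates of a frame chosen among these points, they all have height $o(h)$. Every point of the patch is in $\Omega(R)$ blocks, so it is the intersection of two distinct lines spanned by such points. Thus every point has height $o(h)$. Changing the frame multiplies this bound by $O_d(1)$, and so $h=o(h)$. \done

\head{From patches to a lattice.}
Let $\eps_1$ be the number that Lemma~10 associates with $1/2$. Take $\tau$ very small in terms of $\eps_1$ and $\tau_0$, and take a dense sequence with realizations that attain $d(\tau)=d$. Fix $R$ so large that Lemmas 10 and 12 apply, and that the $o(R)$ in (\ref{spread}) is less than $c\tau R/d$. Only $n$ varies from now on.

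Apply Lemma~10(b) with $\eps=\eps_1/2$ and $\cP'=\cP$. As before, the patches of a group have a common span. If the group has $\Omega(n^2)$ blocks, that span has dimension at least $d$. By Lemma~10(a) most blocks are in tight patches. So the tight patches that span exactly $d$ dimensions hold all but $\eps_1|Z|$ blocks. Take these as a new $\cP'$, and apply Lemma~10(b) with $\eps=1/2$. We get a group $\mathcal G$ with $\Omega(n^2)$ blocks that no closed set separates.

There are finitely many abstract designs on at most $R$ points. So by Lemma~12, each patch $\Pi\in\cP'$ is the image, under a linear map $g_\Pi$, of one of finitely many {\em models\/} in $\K^d$. Here $\K$ is a number field independent of $n$. Choose a finite set $S$ of its places, containing the infinite ones, with three properties: $\cO_S$ is a principal ideal domain, the vectors of the models are $S$-integral, and their nonzero $d\times d$ minors are $S$-units. For $v\notin S$, vectors of a model that lie in a hyperplane modulo $v$ do not span. So they include fewer than $c\tau R/d$ points of $P$.

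Fix $\Pi_0\in\mathcal G$, and use $g_{\Pi_0}$ to identify its span with $\C^d$. The set of points in $\PP^{d-1}(\K)$ is closed. Indeed, if it contains more than $c\tau R$ points of $P$ from a patch $\Pi\in\cP'$, these include a frame. Then $g_\Pi$ can be scaled to have entries in $\K$, and the whole patch is $\K$-rational. In particular all patches of $\mathcal G$ are $\K$-rational. For each $\K$-rational patch, scale $g_\Pi$ to have coprime entries in $\cO_S$.

Let $v\notin S$, and let $w$ be a nonzero linear form modulo $v$. The set $C$ of $\K$-rational points whose reductions satisfy $w=0$ is also closed. To check this for a $\K$-rational patch, let $\bar g\ne0$ be the reduction of $g_\Pi$. If $w\circ\bar g=0$, then $C$ contains all its points except possibly those whose model vectors reduce into $\ker\bar g$. If $w\circ\bar g\ne0$, then $C$ contains only points whose model vectors reduce into $\ker(w\circ\bar g)$. Either kernel lies in a hyperplane.

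If $\bar g$ were singular for some $\Pi\in\mathcal G$, we could choose $w$ with $w\circ\bar g=0$, and $C$ would separate $\Pi$ from $\Pi_0$. Hence $g_\Pi\in GL_d(\cO_S)$ for all $\Pi\in\mathcal G$.

Keep only the blocks of $\mathcal G$, and represent their points by primitive vectors $\mathbf p\in\cO_S^d$. The relation among three vectors of a block has $S$-unit coefficients, because this holds in the models by Cramer's rule. The cross-ratios of the blocks lie in a fixed finite set. So we may apply Lemma~5(a) to a generic plane projection, successively at each $v\in S$. We retain $\Omega(n^2)$ blocks. On them there are functions $\phi_v(p)$, the logarithmic norms of the two coordinates that give the direction, such that
\[
\log|a/a'|_v=\phi_v(q)-\phi_v(p)+O(1)
\]
for each relation $a\mathbf p+a'\mathbf q+a''\mathbf q'=0$ within a block. We normalize the absolute values as for the product formula.

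By that formula, $\sum_{v\in S}\phi_v(p)$ varies by $O(1)$ within a block. By Dirichlet's $S$-unit theorem we can multiply each $\mathbf p$ by an $S$-unit so that $\phi_v(p)=O(1)$ for all but one $v\in S$. Then $\log|a/a'|_v=O(1)$ for every $v\in S$, so the $S$-units $a/a'$ lie in a fixed finite set. A positive proportion of the blocks therefore have the same relations. After scaling each class these read
\[
\mathbf p_3=\mathbf p_1+\mathbf p_2,\qquad\mathbf p_4=\mathbf p_1+\lambda\mathbf p_2 .
\]
A generic linear form now makes this dense sequence additive, contrary to Lemma~2. So no dense sequence exists. Since $T_k^{(r)}(n)\le T_4^{(r)}(n)$, we have proved:

\stm{Theorem 2}{For all fixed $r>k\ge4$ we have $T_k^{(r)}(n)=o(n^2)$. In particular, $n$ points in the real plane with no five collinear span $o(n^2)$ lines of four.}

The two theorems still leave a gap. The proof of Theorem~2 uses compactness several times, and we obtain no rate of decay from it. Is $n^2\exp(-\Theta(\sqrt{\log n}))$ the true order? Does Theorem~2 hold in the complex plane? Can the method show that quadratically many collinear triples force ten points onto a cubic, as conjectured in \cite{ES}?

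\head{Account of sources.}
The use of lattice points on spheres for Question~1 is due to Solymosi and Stojakovi\'c \cite{SS}. Theorem~1 only rearranges the spheres and balances the parameters. Lemma~1 is in the spirit of Solymosi \cite{Solymosi}. The growth of a cubic along a grid in Lemma~2 follows \cite{ES,GT}. Lemma~4 is related to the theorem of Konyagin and \L aba \cite{KL} on sums with a transcendental dilate. Lemma~11 adapts the scaling method of Barak, Dvir, Wigderson and Yehudayoff \cite{BDWY}, of Dvir and Hu \cite{DH}, and of Forster \cite{Forster}. Step~1 of Lemma~12 uses the determinant method of Bombieri and Pila \cite{BP}. The closest precedent we know for combining cell decompositions with rigidity is the work of Currier, Solymosi and Yu \cite{CSY}, which bounds the number of degrees of freedom of extremal incidence configurations.

\begin{thebibliography}{99}
\bibitem{BDWY} Barak, B.; Dvir, Z.; Wigderson, A.; Yehudayoff, A.: Rank bounds for design matrices with applications to combinatorial geometry and locally correctable codes, {\em Proc.\ 43rd STOC} (2011).
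\bibitem{Behrend} Behrend, F.A.: On sets of integers which contain no three terms in arithmetical progression, {\em Proc.\ Nat.\ Acad.\ Sci.\ USA} {\bf 32} (1946).
\bibitem{BP} Bombieri, E.; Pila, J.: The number of integral points on arcs and ovals, {\em Duke Math.\ J.} {\bf 59} (1989).
\bibitem{Brass} Brass, P.: On point sets without $k$ collinear points, in {\em Discrete Geometry} (A.~Bezdek, ed.), Marcel Dekker, 2003.
\bibitem{BMP} Brass, P.; Moser, W.; Pach, J.: {\em Research Problems in Discrete Geometry.} Springer, 2005.
\bibitem{BGS} Burr, S.A.; Gr\"unbaum, B.; Sloane, N.J.A.: The orchard problem, {\em Geom.\ Dedicata} {\bf 2} (1974).
\bibitem{CF} Chazelle, B.; Friedman, J.: A deterministic view of random sampling and its use in geometry, {\em Combinatorica} {\bf 10} (1990).
\bibitem{CSY} Currier, G.; Solymosi, J.; Yu, H.-H.H.: On the structure of extremal point-line arrangements, arXiv:2409.06115.
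\bibitem{DH} Dvir, Z.; Hu, G.: Sylvester--Gallai for arrangements of subspaces, {\em Discrete Comput.\ Geom.} {\bf 56} (2016).
\bibitem{Elekes} Elekes, G.: On linear combinatorics I, {\em Combinatorica} {\bf 17} (1997).
\bibitem{ES} Elekes, G.; Szab\'o, E.: On triple lines and cubic curves: the orchard problem revisited, arXiv:1302.5777.
\bibitem{Elkies} Elkies, N.D.: On some points-and-lines problems and configurations, arXiv:math/0612749.
\bibitem{Faltings} Faltings, G.: Stable $G$-bundles and projective connections, {\em J.~Algebraic Geom.} {\bf 2} (1993).
\bibitem{Forster} Forster, J.: A linear lower bound on the unbounded error probabilistic communication complexity, {\em J.~Comput.\ System Sci.} {\bf 65} (2002).
\bibitem{FK} Furstenberg, H.; Katznelson, Y.: An ergodic Szemer\'edi theorem for commuting transformations, {\em J.~Analyse Math.} {\bf 34} (1978).
\bibitem{GT} Green, B.; Tao, T.: On sets defining few ordinary lines, {\em Discrete Comput.\ Geom.} {\bf 50} (2013).
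\bibitem{Gr} Gr\"unbaum, B.: New views of some old questions of combinatorial geometry, in {\em Teorie Combinatorie, Roma 1973, Tomo~I} (1976).
\bibitem{Is} Ismailescu, D.: Restricted point configurations with many collinear $k$-tuplets, {\em Discrete Comput.\ Geom.} {\bf 28} (2002).
\bibitem{KL} Konyagin, S.; \L aba, I.: Distance sets of well-distributed planar sets for polygonal norms, {\em Israel J.~Math.} {\bf 152} (2006).
\bibitem{PRRW} Petridis, G.; Roche-Newton, O.; Rudnev, M.; Warren, A.: An energy bound in the affine group, {\em Int.\ Math.\ Res.\ Not.} (2022).
\bibitem{Ren} Ren, K.: Discretized radial projections in $\R^d$, arXiv:2309.04097.
\bibitem{Solymosi} Solymosi, J.: Dense arrangements are locally very dense I, {\em SIAM J.~Discrete Math.} {\bf 20} (2006).
\bibitem{SS} Solymosi, J.; Stojakovi\'c, M.: Many collinear $k$-tuples with no $k+1$ collinear points, {\em Discrete Comput.\ Geom.} {\bf 50} (2013); arXiv:1107.0327.
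\bibitem{TV} Tao, T.; Vu, V.: {\em Additive Combinatorics.} Cambridge University Press, 2006.
\bibitem{Toth} T\'oth, C.D.: The Szemer\'edi--Trotter theorem in the complex plane, {\em Combinatorica} {\bf 35} (2015).
\end{thebibliography}
\end{document}
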